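\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{microtype}
\usepackage{xspace}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{thmtools}
\usepackage{thm-restate}

\declaretheorem[name=Theorem]{thm}
\declaretheorem[name=Lemma]{lemma}

\newcommand{\dfvs}{\textsf{DFVS}\xspace}
\newcommand{\fas}{\textsf{FAS}\xspace}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Compress}{\mathsf{Compress}}
\newcommand{\Split}{\mathsf{Split}}
\newcommand{\Improve}{\mathsf{Improve}}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\score}{score}

\newcommand{\defproblem}[3]{\par\vspace{0.5em}\noindent\fbox{\begin{minipage}{0.97\textwidth}
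\textsc{#1}\\ \textbf{Input:} #2\\ \textbf{Output:} #3\end{minipage}}\par\vspace{0.5em}}

\begin{document}

\title{An $O(\log n)$-Approximation Algorithm for\\ Directed Feedback Vertex Set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \emph{feedback vertex set} of a directed graph is a set of vertices that meets every directed cycle. We consider the problem of finding such a set of minimum weight in an arbitrary digraph on $n$ vertices, and give a randomized polynomial time $O(\log n)$-approximation algorithm. For integer weights the ratio is also $O(\log(1+\tau))$, where $\tau$ is the optimum. The same bounds hold for \textsc{Feedback Arc Set}. This improves on the ratio $O(\log n\log\log n)$ obtained in 1995 by Seymour and by Even, Naor, Schieber and Sudan.
\end{abstract}

\section{Introduction}

A \emph{feedback vertex set} of a digraph $G$ is a set of vertices whose deletion leaves no directed cycle. A \emph{feedback arc set} is a set of arcs with the same property. The two minimization problems, \textsc{Directed Feedback Vertex Set} (\dfvs) and \textsc{Feedback Arc Set} (\fas), are both on Karp's list of NP-complete problems~\cite{Karp}, and each reduces to the other with no loss in the approximation ratio~\cite{ENSS}.

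\defproblem{Directed Feedback Vertex Set (DFVS)}{A digraph $G$ on $n$ vertices and weights $w:V(G)\to\mathbb{N}$.}{A feedback vertex set of $G$ of minimum total weight.}

Constant factor approximations are known for several classes of inputs, such as planar digraphs~\cite{GW} and digraphs of bounded independence number~\cite{GMSS}. For tournaments, Lokshtanov, Misra, Mukherjee, Panolan, Philip and Saurabh~\cite{LMMPPS} gave a randomized $2$-approximation, and Modak and Saurabh~\cite{MS} recently reached this ratio deterministically. In general digraphs the Unique Games Conjecture rules out every constant ratio~\cite{GHMRC,Svensson,GL}, and a recent preprint shows that every constant ratio is NP-hard~\cite{OpenAI}.

On the algorithmic side, Leighton and Rao~\cite{LR} obtained the ratio $O(\log^2 n)$ for general digraphs. Seymour~\cite{Seymour} proved a sharper bound on the integrality gap of the cycle covering linear program, and Even, Naor, Schieber and Sudan~\cite{ENSS} turned his argument into a polynomial time algorithm with ratio
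\[
O(\min\{\log n\log\log n,\ \log\tau\log\log\tau\}),
\]
where $\tau$ is the optimum. To our knowledge this ratio has not been improved since. The factor $\log\log n$ is typical of Seymour's recursion. It has been removed for undirected problems such as linear arrangement~\cite{RR} and embedding metrics into trees~\cite{FRT}; see~\cite{Anand} for recent work on cutwidth and pathwidth. In digraphs it also appears in the best known low-diameter decompositions~\cite{BFHL}, where it may well be necessary~\cite{HHWZ}. We show that it is not necessary for approximating feedback sets.

\begin{restatable}{thm}{mainthm}\label{thm:main}
There is a randomized polynomial time algorithm that, given a digraph $G$ on $n$ vertices and weights $w:V(G)\to\mathbb{N}$, always outputs a feedback vertex set of $G$. The expected weight of the output is
\[
O\bigl(\tau\cdot\log(1+\min\{n,\tau\})\bigr),
\]
where $\tau$ is the minimum weight of a feedback vertex set. The same holds for feedback arc sets in digraphs with arc weights.
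\end{restatable}

By Markov's inequality and repetition, the same bound holds with high probability. Our analysis compares the output with an optimal integral solution. It gives no new bound on the integrality gap of the linear program.

\paragraph{Our Methods.}
We show how to turn any algorithm with ratio $\alpha\log(1+\tau)$ into one with a slightly smaller value of $\alpha$, as long as $\alpha$ exceeds an absolute constant. The new algorithm first runs the old one and obtains a solution $F$. It then uses $F$ to build a family of partitions of the digraph, and runs the old algorithm again on their parts. A cheap partition gives an improvement if it breaks $F$ into small groups, or if $F$ and the optimum are distributed differently over its parts. Our main technical result is that a partition of one of these two kinds can always be found.

Several ingredients have earlier counterparts. Using a known solution to guide the search for a better one is the idea of iterative compression~\cite{RSV}, and Gupta, Lee, Li, Manurangsi and W{\l}odarczyk~\cite{GLLMW} obtain approximation algorithms by separating the current solution into small groups. Traub, Vygen and Zenklusen~\cite{TVZ} improve an approximation ratio in small steps, each calling the previous algorithm. Paying for a cut by the decrease in the logarithms of the part sizes is due to Seymour~\cite{Seymour}, and is made explicit in the lopsided cuts of~\cite{BFHL}. Our basic partitioning step sweeps over the stationary distribution of a nonlinear random walk, in the spirit of~\cite{ACL,WFHMR}, and samples labels and thresholds as Kleinberg and Tardos do~\cite{KT}. Finally, we alternate a step that reduces error with a step that reduces cost, a pattern familiar from Dinur's gap amplification~\cite{Dinur}.

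\section{Preliminaries}\label{sec:prelim}

Digraphs may have parallel arcs but no loops. We write $\log$ for the binary logarithm, $\ln$ for the natural logarithm, and $x_+=\max\{x,0\}$. For an unweighted digraph $G$, let $\tau(G)$ be the minimum size of a feedback arc set. Let
\[
h(x)=x\log(1+x).
\]
Our algorithms sample from explicitly given rational distributions.\footnote{With fair coins this is done by rejection sampling. We may cap the number of trials at a polynomial, and return the solution of~\cite{ENSS} if the cap is ever reached. This happens with exponentially small probability and does not affect Theorem~\ref{thm:main}.} Apart from linear programming we use two known results.
\begin{itemize}
\item \fas has a polynomial time $O(\log^2 n)$-approximation algorithm~\cite{LR,ENSS}.
\item Kakutani's theorem~\cite{Kakutani}: let $C\subseteq\mathbb{R}^d$ be nonempty, compact and convex, and let $\Phi$ assign to each $x\in C$ a nonempty convex set $\Phi(x)\subseteq C$. If $\{(x,y):y\in\Phi(x)\}$ is closed, then $x\in\Phi(x)$ for some $x$.
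\end{itemize}

Standard reductions let us work with unweighted \fas.

\begin{lemma}\label{lem:unweighted}
Suppose that a randomized polynomial time algorithm finds, in every unweighted digraph $G$, a feedback arc set of expected size $O(h(\tau(G)))$. Then Theorem~\ref{thm:main} holds.
\end{lemma}

\begin{proof}
Given an instance of \dfvs, replace each vertex $v$ by an arc $v^-v^+$ of weight $w(v)$, and each arc $uv$ by an arc $u^+v^-$ of weight $w(u)$. A feedback vertex set gives a feedback arc set of the same weight. Conversely, mapping each arc to the vertex whose weight it carries turns a feedback arc set into a feedback vertex set of no larger weight.

So consider an instance of \fas with $m$ arcs and optimum $\tau$. After merging parallel arcs we have $m\le n^2$. Let $w_0\geq 0$ be the least integer such that $F_0=\{e:w(e)\le w_0\}$ is a feedback arc set. Then $w_0\le\tau\le w(F_0)\le mw_0$. If $w_0=0$, return $F_0$.

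Otherwise let $\kappa=\max\{1,w_0/m\}$, and form $G'$ by replacing each arc $e$ with $\lceil\min\{w(e),mw_0\}/\kappa\rceil$ parallel unweighted copies. Then $G'$ has at most $m^3$ arcs and $\tau(G')\le\min\{\tau,m^3\}$. Also $\kappa\,\tau(G')\le2\tau$: this is clear if $\kappa=1$, and otherwise $\kappa\,\tau(G')\le\tau+m\kappa=\tau+w_0$.

Compute a feedback arc set $F'$ of $G'$, and let $F$ consist of the arcs all of whose copies lie in $F'$. Then $F$ is a feedback arc set. If it contains an arc of weight above $mw_0$, then $w(F_0)\le\kappa|F'|$, and otherwise $w(F)\le\kappa|F'|$. So the lighter of $F$ and $F_0$ has the required expected weight.
\end{proof}

\paragraph{Partitions.}
Most of the paper concerns an unweighted digraph $D$ with a set $T\subseteq V(D)$ of $N\ge2$ \emph{terminals}. We write $\mu(X)=|X\cap T|$ and $\mu(u)=\mu(\{u\})$, and we fix
\[
L=\lceil\log N\rceil,\qquad \rho=2^{-8},\qquad a=1792/\rho,\qquad \lambda=14aL .
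\]
All partitions are ordered and have nonempty parts. Let $P=(Y_1,\dots,Y_q)$ be a partition of $X\subseteq V(D)$. An arc from $Y_j$ to $Y_i$ with $i<j$ is \emph{backward}. The \emph{cost} and the \emph{entropy} of $P$ are
\[
\cut(P)=\lambda\cdot(\text{number of backward arcs}),\qquad
H(P)=\sum_{Y\in P}\mu(Y)\log\frac{\mu(X)}{\mu(Y)},
\]
where terms with $\mu(Y)=0$ are zero. Note that $H(P)\le L\mu(X)$. To \emph{refine} $P$ is to replace each part $Y$, in place, by a partition $P_Y$ of $Y$. The resulting partition $P'$ satisfies
\begin{equation}\label{eq:additive}
\cut(P')=\cut(P)+\sum_{Y\in P}\cut(P_Y),\qquad H(P')=H(P)+\sum_{Y\in P}H(P_Y).
\end{equation}

\paragraph{The reference solution.}
For the analysis we fix an arbitrary feedback arc set $F^\star$ of $D$ and an arbitrary function $\xi:V(D)\to\mathbb{R}_{\ge0}$ such that
\begin{equation}\label{eq:xi}
\xi(u)\ge\frac{\lambda}{2}\deg_{F^\star}(u)\qquad\text{for all }u\in V(D).
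\end{equation}
Here $\deg_{F^\star}(u)$ is the number of arcs of $F^\star$ incident with $u$. The algorithms know neither $F^\star$ nor $\xi$. With $\xi(Y)=\sum_{u\in Y}\xi(u)$, the \emph{excess} of a partition is
\[
\ex(P)=\sum_{Y\in P}\bigl(\xi(Y)-\mu(Y)\bigr)_+ .
\]
For a refinement as above, $\ex(P')=\sum_{Y\in P}\ex(P_Y)$.

A set $S\subseteq V(D)$ is a \emph{side} if all arcs leaving $S$ lie in $F^\star$, or all arcs entering $S$ lie in $F^\star$. The complement of a side is a side. Given a side $S$, define the \emph{bias} and the \emph{loss} of a vertex set $Y$ by
\[
b(Y)=\mu(Y\cap S)-\mu(Y\setminus S),\qquad \ell(Y)=\min\{\mu(Y\cap S),\,\mu(Y\setminus S)\}.
\]
For a partition $P$ of $X$, let $\gain(P)=\ell(X)-\sum_{Y\in P}\ell(Y)$. The gain measures how well $P$ separates the terminals in $S$ from the other terminals. Loss and gain do not change when $S$ is complemented.

\begin{lemma}\label{lem:basic}
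Let $X\subseteq V(D)$.
\begin{itemize}
\item[(i)] For every side and every partition $P$ of $X$, we have $\gain(P)=\sum_{Y\in P}b(Y)_+-b(X)_+$.
\item[(ii)] For every side and every partition $P$ of $X$, we have $0\le\gain(P)\le H(P)$.
\item[(iii)] If $\mu(X)\ge2$, then there is a side for which $\ell(X)\ge\mu(X)/3$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from $\ell(Y)=\mu(Y\cap S)-b(Y)_+$, and it implies $\gain(P)\ge0$. For the upper bound in (ii), assume $\mu(X)>0$ and let $Y\in P$ maximize $\mu(Y)$. Then
\[
\gain(P)\le\ell(X)-\ell(Y)\le\mu(X)-\mu(Y)\le\mu(X)\log\frac{\mu(X)}{\mu(Y)}\le H(P).
\]
For (iii), take a suffix of a topological order of $D-F^\star$ that contains exactly $\lfloor\mu(X)/2\rfloor$ terminals of $X$.
\end{proof}

\section{The Algorithm}\label{sec:algo}

We first explain the plan informally. Suppose that an algorithm $\cA$ finds solutions of size $\alpha h(\tau)$, where $\alpha$ is large, and that on our input it returns a solution $F$ of about this size. We place a terminal on each arc of $F$. We let $F^\star$ be an optimal solution, and we scale its degrees to a function $\xi$ with total $N=|F|$. Given a partition $P$, we can build a new solution: delete the backward arcs, and in each part either keep $F$ or run $\cA$ again. There are two ways to profit. If $H(P)$ is large, then the parts are small, and so is the logarithm in the guarantee of $\cA$. If $\ex(P)$ is large, then some parts hold much less than their share of $F^\star$, and in these parts $\cA$ beats $F$. Together these save $\Omega(H(P)/L+\ex(P))$ arcs. So we look for a partition with a large value of
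\[
\score(P)=H(P)+L\cdot\ex(P)-\frac{\cut(P)}{2a}.
\]

Suppose that we never see such a partition. Roughly speaking, every cheap partition that we produce then has small excess, and its entropy is far below its cost. We show that this leads to a contradiction.

The main tool is a procedure $\Compress$. It turns any partition $Q$ into a random partition of cost $O(H(Q))$. Up to an error governed by the excess, it keeps a constant fraction of the gain that comes from the clearly biased parts of $Q$, and it does so for every side. Compressing the partition into singletons gives a way to split any set $X$ at cost $O(L\mu(X))$ while gaining a constant fraction of $\ell(X)$. Now split seven times in succession and compress the result. The repetition raises the gain enough to make up for what compression loses. It also multiplies the cost by seven. But entropy is far below cost, so after compression the cost is much smaller than it was at the start.

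After $O(\log L)$ such rounds we can split $X$ at cost $O(\mu(X))$ and still gain a constant fraction of $\ell(X)$. By Lemma~\ref{lem:basic}, such a split has entropy $\Omega(\mu(X))$. So its entropy is comparable to its cost, which is the contradiction.

The next three subsections treat compression, the repeated splitting, and the improvement of $\cA$.

\subsection{Compressing a partition}

Let $Q$ be a partition of a set $X$ with $\mu(X)>0$. We call the parts $Z\in Q$ with $\mu(Z)>0$ \emph{labels}, and put $q_Z=\mu(Z)/\mu(X)$. For each label fix a rational number $\omega_Z$ with $O(\log N)$ bits such that
\[
\ln(1/q_Z)\le\omega_Z\le\log(1/q_Z).
\]

For a nonempty set $W\subseteq X$ we consider the following system. Its variables are $p_Z(u)\ge0$ and $f_Z(e)\ge0$, for each label $Z$, vertex $u\in W$ and arc $e$ of $D[W]$. We abbreviate $p(u)=\sum_Zp_Z(u)$. We write $f_Z^{\rm out}(u)$ and $f_Z^{\rm in}(u)$ for the sums of $f_Z$ over the arcs leaving and entering $u$.
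\begin{align}
\sum_{u\in W}p(u)&=1,\label{eq:lp0}\\
f_Z(e)&\le\frac{\lambda}{128}\,p_Z(u)&&\text{for all $Z$ and $e=uv$},\label{eq:lp1}\\
f_Z^{\rm out}(u)-f_Z^{\rm in}(u)&=\mu(u)\bigl(\mathbf{1}[u\in Z]\,p(u)-p_Z(u)\bigr)&&\text{for all $Z$ and $u$},\label{eq:lp2}\\
\frac{\lambda}{128}\sum_Z\sum_{e=uv}\bigl(p_Z(u)-p_Z(v)\bigr)_+&\le\sum_Z\omega_Z\sum_{u\in W}\mu(u)\,p_Z(u).\label{eq:lp3}
\end{align}
Think of $p_Z(u)$ as the rate at which $u$ is removed from $W$ in a part labeled $Z$. The flow $f_Z$ leads from the removed terminals that belong to $Z$ to the removed terminals that are labeled $Z$.

\begin{lemma}\label{lem:lp}
The system \eqref{eq:lp0}--\eqref{eq:lp3} has a solution, and one can be found in polynomial time.
\end{lemma}

\begin{proof}
With an auxiliary variable for each positive part in \eqref{eq:lp3}, the system is a linear program of polynomial size. So it suffices to prove that it is feasible.

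Let $\theta$ assign a number $\theta_Z(e)\in[0,1]$ to each label and arc. Consider the following continuous time Markov chain on the pairs $(u,Z)$. For each arc $e=uv$ it moves from $(u,Z)$ to $(v,Z)$ at rate $\lambda\theta_Z(e)/128$. If $u$ is a terminal, it also moves at rate $1$ from $(u,Z)$ to $(u,Z_u)$, where $Z_u$ is the label containing $u$. For a probability vector $p$ put
\[
f_Z(e)=\frac{\lambda}{128}\,\theta_Z(e)\,p_Z(u)\qquad(e=uv).
\]
Then \eqref{eq:lp0} and \eqref{eq:lp1} hold, and \eqref{eq:lp2} says exactly that $p$ is stationary.

Let $\Phi(p,\theta)$ be the set of pairs $(p',\theta')$ such that $p'$ is a stationary distribution for $\theta$, and such that for all $Z$ and $e=uv$,
\[
\theta'_Z(e)=1\ \text{ if }p_Z(u)>p_Z(v),\qquad\theta'_Z(e)=0\ \text{ if }p_Z(u)<p_Z(v).
\]
These sets are nonempty and convex, and the graph of $\Phi$ is closed. By Kakutani's theorem there is a pair $(p,\theta)\in\Phi(p,\theta)$. We verify \eqref{eq:lp3} for this pair.

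If $p_Z(u)=0$, then $f_Z^{\rm out}(u)=0$, so \eqref{eq:lp2} forces both $f_Z^{\rm in}(u)=0$ and $\mu(u)\mathbf{1}[u\in Z]p(u)=0$. Thus $p_Z$ is positive at both ends of every arc with $f_Z(e)>0$, and $p_{Z_u}(u)>0$ for every terminal $u$ with $p(u)>0$. This makes the logarithms below finite, once terms with coefficient zero are omitted.

If $p_Z(u)>p_Z(v)$ for an arc $e=uv$, then $f_Z(e)=\lambda p_Z(u)/128$. If $p_Z(u)<p_Z(v)$, then $f_Z(e)=0$. Using $x-y\le x\ln(x/y)$, and then \eqref{eq:lp2}, we get
\begin{align*}
\frac{\lambda}{128}\sum_Z\sum_{e=uv}\bigl(p_Z(u)-p_Z(v)\bigr)_+
&\le\sum_Z\sum_{e=uv}f_Z(e)\bigl(\ln p_Z(u)-\ln p_Z(v)\bigr)\\
&=\sum_Z\sum_{u\in W}\bigl(f_Z^{\rm out}(u)-f_Z^{\rm in}(u)\bigr)\ln p_Z(u)\\
&=\sum_{u\in W\cap T}\Bigl(p(u)\ln p_{Z_u}(u)-\sum_Zp_Z(u)\ln p_Z(u)\Bigr)\\
&\le\sum_{u\in W\cap T}\sum_Zp_Z(u)\ln\frac{p(u)}{p_Z(u)}\\
&\le\sum_{u\in W\cap T}\sum_Zp_Z(u)\ln\frac1{q_Z}.
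\end{align*}
The fourth line uses $p_{Z_u}(u)\le p(u)$. The fifth is Gibbs' inequality for the distributions $(p_Z(u)/p(u))_Z$ and $(q_Z)_Z$. Since $\ln(1/q_Z)\le\omega_Z$, this proves \eqref{eq:lp3}.
\end{proof}

Algorithm~\ref{alg:compress} uses Lemma~\ref{lem:lp} to remove one part at a time. The labels and the numbers $\omega_Z$ stay fixed throughout the loop.

\begin{algorithm}[ht]
\caption{Compressing a partition $Q$ of $X$.}\label{alg:compress}
\begin{algorithmic}[1]
\Procedure{$\Compress$}{$X,Q$}
\If{$\mu(X)=0$} \Return $(X)$\EndIf
\State with probability $1/2$, work in the reverse of $D$, and reverse the order of the output
\State $W\gets X$; $P\gets()$
\While{$W\ne\emptyset$}
\State solve \eqref{eq:lp0}--\eqref{eq:lp3} for $W$; let $M_Z=\max_up_Z(u)$ and $M=\sum_ZM_Z$
\State pick a label $Z$ with probability $M_Z/M$, and pick $t\in(0,M_Z]$ uniformly
\State $Y\gets\{u\in W:p_Z(u)\ge t\}$; give $Y$ the label $Z$
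\State put $Y$ at the front of $P$; $W\gets W\setminus Y$
\EndWhile
\State\Return $P$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:compress}
$\Compress(X,Q)$ runs in polynomial time and returns a partition $P$ of $X$ such that
\begin{itemize}
\item[(i)] $\E\cut(P)\le128\,H(Q)$, and
\item[(ii)] for every side $S$,
\[
\E\sum_{Y\in P}b(Y)_+\ \ge\ \frac12\sum_{Z\in Q}\Bigl(b(Z)-\frac{\mu(Z)}{32}\Bigr)_+-\frac{\E\ex(P)}{32}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
The case $\mu(X)=0$ is trivial. Every set $Y$ is nonempty, so there are at most $|X|$ iterations. We first analyze the run in which $D$ is not reversed. Let $U_Z$ be the union of the parts that receive label $Z$.

Consider one iteration and condition on all earlier ones. For $u,v\in W$,
\[
\Pr[\text{label }Z,\ u\in Y]=\frac{p_Z(u)}M,\qquad
\Pr[\text{label }Z,\ u\in Y,\ v\notin Y]=\frac{(p_Z(u)-p_Z(v))_+}M .
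\]
Summing \eqref{eq:lp2} over $u\in W$ gives $\sum_{u\in W}\mu(u)p_Z(u)=\sum_{u\in W\cap Z}\mu(u)p(u)$. In other words, the expected increase of $\mu(U_Z)$ in this iteration equals the expectation of $\mu(Y\cap Z)$. The sets $Y$ partition $X$, so adding up the iterations gives
\begin{equation}\label{eq:mass}
\E\,\mu(U_Z)=\mu(Z).
\end{equation}
The backward arcs created in this iteration are the arcs from $Y$ to $W\setminus Y$. By \eqref{eq:lp3}, their expected cost is at most $128$ times the expected increase of $\sum_Z\omega_Z\mu(U_Z)$. With \eqref{eq:mass} we get $\E\cut(P)\le128\sum_Z\omega_Z\mu(Z)\le128H(Q)$. Reversing both the arcs and the order of the parts preserves the cost, so the same bound holds in the other run. This proves (i).

Next suppose that all arcs leaving $S$ lie in $F^\star$, and stay with the unreversed run. In one iteration, by \eqref{eq:lp1} and \eqref{eq:xi}, the total value of $f_Z$ on the arcs leaving $S$ is at most $\frac1{64}\sum_{u\in W}\xi(u)p_Z(u)$. Summing \eqref{eq:lp2} over $u\in W\cap S$ therefore gives
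\[
\sum_{u\in W\cap Z\cap S}\mu(u)p(u)\le\sum_{u\in W\cap S}\mu(u)p_Z(u)+\frac1{64}\sum_{u\in W}\xi(u)p_Z(u).
\]
Dividing by $M$ and adding up the iterations as before, we obtain
\[
\mu(Z\cap S)\le\E\Bigl[\mu(U_Z\cap S)+\frac{\xi(U_Z)}{64}\Bigr].
\]
Since $b(Y)=2\mu(Y\cap S)-\mu(Y)$ for every set $Y$, this and \eqref{eq:mass} imply
\[
b(Z)-\frac{\mu(Z)}{32}\le\E\Bigl[b(U_Z)+\frac{\xi(U_Z)-\mu(U_Z)}{32}\Bigr]
\le\E\sum_{Y\in P,\ Y\subseteq U_Z}\Bigl(b(Y)_++\frac{(\xi(Y)-\mu(Y))_+}{32}\Bigr).
\]
The right-hand side is nonnegative, so it also bounds the positive part of the left-hand side. We sum over the labels, noting that the other parts of $Q$ contribute zero:
\[
\sum_{Z\in Q}\Bigl(b(Z)-\frac{\mu(Z)}{32}\Bigr)_+\le\E\Bigl[\sum_{Y\in P}b(Y)_++\frac{\ex(P)}{32}\Bigr].
\]
If instead all arcs entering $S$ lie in $F^\star$, the same inequality holds for the reversed run. So for every side it holds in at least one of the two equally likely runs. The quantity in square brackets is nonnegative in the other run, and (ii) follows.
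\end{proof}

\subsection{Finding partitions of large score}

The procedure $\Split_i$ of Algorithm~\ref{alg:split} alternates repetition and compression. Every call uses fresh randomness.

\begin{algorithm}[ht]
\caption{Splitting a set $X$ at level $i\ge0$.}\label{alg:split}
\begin{algorithmic}[1]
\Procedure{$\Split_i$}{$X$}
\If{$i=0$} \Return $\Compress(X,\text{a partition of $X$ into singletons})$\EndIf
\State $Q_0\gets(X)$
\For{$j=0,\dots,6$}
\State obtain $Q_{j+1}$ from $Q_j$ by replacing each part $Y$ with $\Split_{i-1}(Y)$
\EndFor
\State\Return $\Compress(X,Q_7)$
\EndProcedure
\end{algorithmic}
\end{algorithm}

We will use the intermediate partitions of a call as well as its output. The \emph{candidates} of a call $\Split_i(X)$ are the following partitions of $X$:
\begin{itemize}
\item the trivial partition $(X)$, and the partition returned by the call;
\item if $i\ge1$, every partition obtained from some $Q_j$ with $0\le j\le6$ by replacing each part $Y$ with a candidate of the call $\Split_{i-1}(Y)$ made in iteration $j$.
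\end{itemize}
In particular $Q_7$ is a candidate. Let $c_i(X)$ be the expected cost of the partition returned by $\Split_i(X)$. With $P$ ranging over the candidates of the call, define
\begin{gather*}
s_i(X)=\E\max_P\Bigl(H(P)-\frac{\cut(P)}a\Bigr),\qquad
d_i(X)=\E\max_P\Bigl(L\ex(P)-\frac{\cut(P)}a\Bigr),\\
\delta_i(X)=\frac{s_i(X)+d_i(X)}L .
\end{gather*}
These numbers are not random. They are nonnegative because $(X)$ is a candidate. The numbers $s_i(X)$ and $d_i(X)$ measure the two kinds of profit described in the overview.

For a call with $i\ge1$, let $K=\E\cut(Q_7)$. By \eqref{eq:additive}, $\E\cut(Q_j)\le K$ for all $j$. Refining $Q_j$ with the best candidate of each of its parts gives a candidate of the whole call. So by \eqref{eq:additive} and $H(Q_j)\ge0$, for $0\le j\le6$ we have
\begin{equation}\label{eq:children}
\E\sum_{Y\in Q_j}s_{i-1}(Y)\le s_i(X)+\frac Ka,\qquad
\E\sum_{Y\in Q_j}d_{i-1}(Y)\le d_i(X)+\frac Ka .
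\end{equation}

We first show that the cost falls geometrically with the level, unless $s_i(X)$ is large.

\begin{lemma}\label{lem:cost}
For all $i\ge0$ and all nonempty $X\subseteq V(D)$,
\[
c_i(X)\le128\,\rho^iL\mu(X)+256\,s_i(X).
\]
Moreover, if $i\ge1$, then $K/a\le\rho^iL\mu(X)+2\rho\,s_i(X)$.
\end{lemma}

\begin{proof}
We use induction on $i$. The case $i=0$ follows from Lemma~\ref{lem:compress}(i). For $i\ge1$, the induction hypothesis and \eqref{eq:children} give
\[
K=\sum_{j=0}^6\E\sum_{Y\in Q_j}c_{i-1}(Y)\le896\,\rho^{i-1}L\mu(X)+1792\Bigl(s_i(X)+\frac Ka\Bigr).
\]
Dividing by $a=1792/\rho$, we get $K/a\le\frac12\rho^iL\mu(X)+\rho s_i(X)+\rho K/a$. As $\rho\le\frac12$, the bound on $K/a$ follows. Since $Q_7$ is a candidate, $\E H(Q_7)\le s_i(X)+K/a$. Lemma~\ref{lem:compress}(i) now gives
\[
c_i(X)\le128\,\E H(Q_7)\le128\,\rho^iL\mu(X)+128(1+2\rho)\,s_i(X).\qedhere
\]
\end{proof}

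Next we show that the gain survives at all levels, unless $\delta_i(X)$ is large. Let
\[
\beta_0=\rho,\qquad\beta_i=\beta_{i-1}+(4\rho)^i .
\]
Then $\beta_i\le1/8$ for every $i$. It is essential that this error term does not grow by a constant factor per level. The seventh repetition in $\Split_i$ is there to prevent such growth.

\begin{lemma}\label{lem:gain}
For all $i\ge0$, all nonempty $X\subseteq V(D)$ and every side $S$, the partition $P$ returned by $\Split_i(X)$ satisfies
\[
\E\gain(P)\ge\frac18\Bigl(\ell(X)-\beta_i\mu(X)-4^i\delta_i(X)\Bigr).
\]
\end{lemma}

\begin{proof}
Complementing $S$ if necessary, assume that $b(X)\le0$. Then $\ell(X)=\mu(X\cap S)$, and by Lemma~\ref{lem:basic}(i) the gain of any partition of $X$ is the sum of $b(Y)_+$ over its parts. Since $P$ is a candidate, Lemma~\ref{lem:cost} gives
\begin{equation}\label{eq:exP}
\E\ex(P)\le\frac{d_i(X)+c_i(X)/a}L\le\delta_i(X)+\rho^{i+1}\mu(X).
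\end{equation}

We use induction on $i$. For the partition into singletons, $\sum_Z(b(Z)-\mu(Z)/32)_+=\frac{31}{32}\ell(X)$. So for $i=0$, Lemma~\ref{lem:compress}(ii) and \eqref{eq:exP} give
\[
\E\gain(P)\ge\frac{31}{64}\ell(X)-\frac{\delta_0(X)+\rho\mu(X)}{32},
\]
which implies the claim.

Let $i\ge1$, and put $\Delta=2\delta_i(X)+2\rho^i\mu(X)$. By \eqref{eq:exP}, $\E\ex(P)\le\Delta$. By \eqref{eq:children} and Lemma~\ref{lem:cost}, for $0\le j\le6$,
\begin{equation}\label{eq:Delta}
\E\sum_{Y\in Q_j}\delta_{i-1}(Y)\le\delta_i(X)+\frac{2K}{aL}\le\Delta .
\end{equation}

\emph{The first six repetitions.} Let $g_j=\E\gain(Q_j)$ and $A=\ell(X)-\beta_{i-1}\mu(X)-4^{i-1}\Delta$. The parts of $Q_j$ have expected total loss $\ell(X)-g_j$. Applying the induction hypothesis to each of them and using \eqref{eq:Delta}, we get
\[
g_{j+1}\ge g_j+\frac18(A-g_j).
\]
As $g_0=0$, this gives $g_6\ge(1-(7/8)^6)A$. We have $(7/8)^6<1/2$ and $g_6\ge0$. So, whatever the sign of $A$,
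\begin{equation}\label{eq:g6}
\E\sum_{Y\in Q_6}b(Y)_+=g_6\ge\frac A2 .
\end{equation}

\emph{The seventh repetition.} Condition on $Q_6$. Let $Y\in Q_6$, and let $P_Y$ be the output of the call $\Split_{i-1}(Y)$ that refines it. We claim that
\begin{equation}\label{eq:seventh}
\E\sum_{Z\in P_Y}\Bigl(b(Z)-\frac{\mu(Z)}{32}\Bigr)_+\ge\frac{b(Y)_+}2-\frac{4^{i-1}\delta_{i-1}(Y)}8 .
\end{equation}
This is trivial if $b(Y)\le0$. If $b(Y)\ge\mu(Y)/16$, then the sum is always at least $b(Y)-\mu(Y)/32\ge b(Y)/2$. In the remaining case $0<b(Y)<\mu(Y)/16$, so $\ell(Y)\ge\frac{15}{32}\mu(Y)$. The induction hypothesis and $\beta_{i-1}\le\frac18$ then give
\[
\E\gain(P_Y)\ge\frac{11}{256}\mu(Y)-\frac{4^{i-1}\delta_{i-1}(Y)}8\ge\frac{\mu(Y)}{32}-\frac{4^{i-1}\delta_{i-1}(Y)}8 .
\]
By Lemma~\ref{lem:basic}(i), the left-hand side of \eqref{eq:seventh} is at least
\[
\E\sum_{Z\in P_Y}b(Z)_+-\frac{\mu(Y)}{32}=b(Y)+\E\gain(P_Y)-\frac{\mu(Y)}{32},
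\]
and \eqref{eq:seventh} follows in this case too.

\emph{The compression.} Summing \eqref{eq:seventh} over $Y\in Q_6$ and using \eqref{eq:Delta} and \eqref{eq:g6}, we get
\[
\E\sum_{Z\in Q_7}\Bigl(b(Z)-\frac{\mu(Z)}{32}\Bigr)_+\ge\frac A4-\frac{4^{i-1}\Delta}8 .
\]
So Lemma~\ref{lem:compress}(ii) gives
\[
\E\gain(P)\ge\frac A8-\frac{4^{i-1}\Delta}{16}-\frac\Delta{32}
\ge\frac18\Bigl(\ell(X)-\beta_{i-1}\mu(X)-2\cdot4^{i-1}\Delta\Bigr).
\]
Since $2\cdot4^{i-1}\Delta=4^i\delta_i(X)+(4\rho)^i\mu(X)$, this is the required bound.
\end{proof}

We use the level $k=\lceil(\log L)/8\rceil$. It satisfies $\rho^kL\le1$ and $4^k\le4L^{1/4}$. At this level the last two lemmas together force a profit.

\begin{lemma}\label{lem:profit}
If $\mu(X)\ge2$, then $\mu(X)\le80\,s_k(X)+20L^{-3/4}\bigl(s_k(X)+d_k(X)\bigr)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}(iii) there is a side with $\ell(X)\ge\mu(X)/3$. Let $P$ be the output of $\Split_k(X)$. We use Lemma~\ref{lem:gain}, Lemma~\ref{lem:basic}(ii), the fact that $P$ is a candidate, and Lemma~\ref{lem:cost}, in this order:
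\[
\frac5{192}\mu(X)-\frac{L^{1/4}}2\delta_k(X)\le\E\gain(P)\le\E H(P)\le s_k(X)+\frac{c_k(X)}a\le2s_k(X)+\frac{\mu(X)}{3584}.
\]
Since $\frac5{192}-\frac1{3584}\ge\frac1{40}$, the lemma follows.
\end{proof}

A single call might yield a profit of only $\Theta(\mu(X))$, which is too little for our running time analysis. So we accumulate profit over $L$ rounds. Start with $P_0=(V(D))$. In round $t=0,\dots,L-1$, call $\Split_k(X)$ for every $X\in P_t$, and obtain $P_{t+1}$ by replacing each $X$ with a candidate that maximizes $H-\cut/a$.

Let $\cF$ be the family of all partitions obtained from some $P_t$ with $t<L$ by replacing each part with any candidate of its call in round $t$. Thus $P_0,\dots,P_L\in\cF$. A \emph{piece} is a set that is a part of some member of $\cF$. The family $\cF$ may be exponentially large, and we store it implicitly as the record of all calls.

\begin{lemma}\label{lem:family}
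The family $\cF$ is constructed from $(D,T)$ in polynomial time, and has the following properties.
\begin{itemize}
\item[(i)] Every vertex lies in at most $10L^2$ pieces.
\item[(ii)] Given an integer $g(Y)$ for every piece $Y$, a partition $P\in\cF$ that minimizes $\cut(P)/\lambda+\sum_{Y\in P}g(Y)$ can be found in polynomial time.
\item[(iii)] For all $F^\star$ and $\xi$ satisfying \eqref{eq:xi}, we have $\E\max_{P\in\cF}\score(P)\ge NL^{3/4}/164$.
\end{itemize}
\end{lemma}

\begin{proof}
Every vertex belongs to the input of $L(1+7+\dots+7^k)\le9L^2$ calls of $\Split$, counting all levels. Every piece other than $V(D)$ is a part of the output of some call. This proves (i), and shows that there are polynomially many calls.

Consider an objective that is a multiple of $\cut(P)$ plus a sum of terms, one for each part of $P$. Once $j$ is fixed in the definition of a candidate, the choices for different parts of $Q_j$ contribute separately, by \eqref{eq:additive}. So the best candidate of every call, and then the best member of $\cF$, can be computed bottom-up. This proves (ii). The objective $H-\cut/a$ has this form up to an additive constant. Its values can be compared exactly, since $2^{aH(P)-\cut(P)}$ is a rational number with polynomially many bits. Hence the construction takes polynomial time.

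For (iii), let $\Psi=\E\max_{P\in\cF}\score(P)$ and $\sigma_t=H(P_t)-\cut(P_t)/a$. We have $\sigma_0=0$. By \eqref{eq:additive}, the increment $\sigma_{t+1}-\sigma_t$ is nonnegative, and its expectation given $P_t$ is $\sum_{X\in P_t}s_k(X)$. Since $\E\sigma_L\le\Psi$, we can fix an index $t<L$ with
\begin{equation}\label{eq:sums}
\E\sum_{X\in P_t}s_k(X)\le\frac\Psi L .
\end{equation}
From $\sigma_t\ge0$ we get $\cut(P_t)/a\le H(P_t)\le2\score(P_t)$, and so
\begin{equation}\label{eq:base}
\frac{\E\cut(P_t)}a\le\E H(P_t)\le2\Psi .
\end{equation}
Replace each $X\in P_t$ with a candidate that maximizes $L\ex-\cut/a$, and call the result $P\in\cF$. Then
\begin{equation}\label{eq:sumd}
\E\sum_{X\in P_t}d_k(X)=\E\Bigl[L\ex(P)-\frac{\cut(P)-\cut(P_t)}a\Bigr]\le\Psi+2\Psi=3\Psi .
\end{equation}

We now count the terminals. Each part of $P_t$ with exactly one terminal contributes $\log N\ge L/2$ to $H(P_t)$. By \eqref{eq:base}, the expected number of such parts is at most $4\Psi/L$. To the parts with at least two terminals we apply Lemma~\ref{lem:profit}, together with \eqref{eq:sums} and \eqref{eq:sumd}. This gives
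\[
N\le\frac{4\Psi}L+\frac{80\Psi}L+20L^{-3/4}\Bigl(\frac\Psi L+3\Psi\Bigr)\le164\,L^{-3/4}\,\Psi.\qedhere
\]
\end{proof}

\subsection{Improving an approximation algorithm}

Fix an integer $m\ge4$. An \emph{$\alpha$-algorithm} is a randomized algorithm that, on every unweighted digraph $G$ with at most $m$ arcs, always outputs a feedback arc set, and whose output has expected size at most $\alpha h(\tau(G))$.

Given such an algorithm $\cA$, Algorithm~\ref{alg:improve} defines a new algorithm $\Improve_\cA$. It works in a subdivision $D$ of $G$, in which each arc of $G$ corresponds to a path with one or two arcs. For $Y\subseteq V(D)$, let $G_Y$ be the subgraph of $G$ formed by the arcs whose paths lie entirely in $D[Y]$.

\begin{algorithm}[ht]
\caption{One improvement step.}\label{alg:improve}
\begin{algorithmic}[1]
\Procedure{$\Improve_\cA$}{$G$}
\State $F\gets\cA(G)$
\If{$|F|\le1$} \Return $F$\EndIf
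\State obtain $D$ from $G$ by subdividing each arc of $F$ once; let $T$ be the set of new vertices
\State construct the family $\cF$ of Lemma~\ref{lem:family} for $(D,T)$
\For{each piece $Y$}
\State $F_Y\gets$ the smaller of $\cA(G_Y)$ and $\{e\in F:\text{the vertex subdividing $e$ lies in }Y\}$
\EndFor
\State find $P\in\cF$ minimizing $\cut(P)/\lambda+\sum_{Y\in P}|F_Y|$\label{line:best}
\State\Return $\bigcup_{Y\in P}F_Y\ \cup\ \{e\in E(G):\text{the path of $e$ contains a backward arc of }P\}$
\EndProcedure
\end{algorithmic}
\end{algorithm}

Let $\alpha_0$ be an absolute constant so large that $4/\alpha_0+(\log y)/y\le1/(14a)$ for all $y\ge\alpha_0/2$. Let
\[
\gamma=\frac1{1148\,\lceil\log m\rceil^{1/4}} .
\]

\begin{lemma}\label{lem:improve}
If $\cA$ is an $\alpha$-algorithm and $\alpha\ge\alpha_0$, then $\Improve_\cA$ is a $(1-\gamma/8)\alpha$-algorithm.
\end{lemma}

\begin{proof}
A directed cycle of $G$ corresponds to a directed cycle of $D$. The latter either contains a backward arc of $P$ or lies inside one part $Y$. In the second case both choices for $F_Y$ meet the cycle. So the output is a feedback arc set. Its size is at most the objective in line~\ref{line:best}.

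Let $\tau=\tau(G)$. If $\tau=0$, then $F=\emptyset$ and we are done. So let $\tau\ge1$, and put $B=\alpha h(\tau)$ and $N=|F|$. Let $R$ be the expected size of the output conditioned on $F$. We will prove that
\begin{equation}\label{eq:goal}
R\le\frac{N+B}2-\frac{\gamma B}8 .
\end{equation}
Since $\E N\le B$, this implies the lemma.

The trivial partition belongs to $\cF$, so $R\le\min\{N,B\}$. This bound also holds if $N\le1$. It proves \eqref{eq:goal} when $|N-B|\ge\gamma B/4$. From now on fix $F$ with $|N-B|<\gamma B/4$. In particular $N\ge B/2$.

\emph{The reference solution.} Let $y=N/\tau$. Then $y\ge\frac\alpha2\log(1+\tau)\ge\alpha_0/2$, and by the choice of $\alpha_0$,
\[
L\le1+\log\tau+\log y\le2\log(1+\tau)+\log y\le\frac{4y}\alpha+\log y\le\frac y{14a}.
\]
Thus $\lambda\le N/\tau$. Take a minimum feedback arc set of $G$, and choose one arc of $D$ on the path of each of its arcs. This gives a feedback arc set $F^\star$ of $D$ with $\tau$ arcs. Define
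\[
\xi(u)=\frac N{2\tau}\deg_{F^\star}(u).
\]
Then \eqref{eq:xi} holds, and $\xi(V(D))=N$.

\emph{The value of one partition.} Condition on $\cF$ and let $P\in\cF$. For $Y\in P$ put $x_Y=\mu(Y)/N$ and $z_Y=\xi(Y)/N$, so that $\sum_Yx_Y=\sum_Yz_Y=1$. At most $\tau z_Y$ arcs of $F^\star$ lie in $D[Y]$, and hence $\tau(G_Y)\le\tau z_Y$. For $z\in[0,1]$ let
\[
\varphi(z)=\frac{h(\tau z)}{h(\tau)}=z\cdot\frac{\log(1+\tau z)}{\log(1+\tau)} .
\]
Over the randomness of the call $\cA(G_Y)$ we have $\E|F_Y|\le\min\{Nx_Y,\,B\varphi(z_Y)\}$. With $\Gamma=\sum_Y(x_Y-\varphi(z_Y))_+$, it follows that
\begin{equation}\label{eq:value}
\sum_{Y\in P}\E|F_Y|\le\max\{N,B\}\,(1-\Gamma)\le\max\{N,B\}-N\Gamma .
\end{equation}

We bound the excess and the entropy of $P$ in terms of $\Gamma$. Since $\varphi(z)\le z$,
\begin{equation}\label{eq:exGamma}
\frac{\ex(P)}N=\sum_Y(z_Y-x_Y)_+=\sum_Y(x_Y-z_Y)_+\le\Gamma .
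\end{equation}
The inequality $\tau z/(1+\tau z)\le\ln(1+\tau z)$ shows that $0\le\varphi'\le2$ on $[0,1]$. Therefore
\begin{equation}\label{eq:threeGamma}
\sum_Y\bigl(x_Y-\varphi(x_Y)\bigr)\le\sum_Y\Bigl(x_Y-\varphi(z_Y)+2(z_Y-x_Y)_+\Bigr)\le3\Gamma .
\end{equation}
The function $r\mapsto1-\log(1+\tau2^{-r})/\log(1+\tau)$ is concave and vanishes at $r=0$. It is at least $1/2$ at $r=L$, because $\tau2^{-L}\le\tau/N\le1/\lambda\le1/3$ and $\log(4/3)<1/2$. So it is at least $r/(2L)$ on $[0,L]$. Every nonzero $x_Y$ is at least $1/N$, so we may take $r=\log(1/x_Y)$, and we get
\[
x_Y-\varphi(x_Y)\ge\frac{x_Y\log(1/x_Y)}{2L}.
\]
Now \eqref{eq:threeGamma} gives $H(P)\le6NL\Gamma$. With \eqref{eq:exGamma} we obtain $H(P)+L\ex(P)\le7NL\Gamma$. We insert this into \eqref{eq:value} and recall that $\lambda=14aL$:
\[
\frac{\cut(P)}\lambda+\sum_{Y\in P}\E|F_Y|\le\max\{N,B\}-\frac{\score(P)}{7L}.
\]

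\emph{The best partition.} Apply the last inequality to a member of $\cF$ of maximum score. This member does not depend on the calls $\cA(G_Y)$, and line~\ref{line:best} finds a partition whose objective is no larger. We take the expectation over $\cF$ and use Lemma~\ref{lem:family}(iii). Since $N\le m$,
\[
R\le\max\{N,B\}-\frac N{1148\,L^{1/4}}\le\frac{N+B}2+\frac{\gamma B}8-\gamma N .
\]
As $N\ge B/2$, this proves \eqref{eq:goal}.
\end{proof}

It remains to iterate the improvement and to bound the running time.

\mainthm*

\begin{proof}
By Lemma~\ref{lem:unweighted} it suffices to find a feedback arc set of expected size $O(h(\tau(G)))$ in an unweighted digraph $G$. Let $m$ be its number of arcs. We may assume that $m\ge4$. In every call we discard isolated vertices, and we return $\emptyset$ at once if there are no arcs.

Let $\cA_0$ be a polynomial time $O(\log^2n)$-approximation algorithm for \fas. Since $h(\tau)\ge\tau$ for all integers $\tau\ge0$, it is an $\alpha$-algorithm for some $\alpha=O(\log^2m)$. Define $\cA_{j+1}=\Improve_{\cA_j}$. By Lemma~\ref{lem:improve}, each step multiplies the guarantee by $1-\gamma/8$ until it falls below $\alpha_0$. So $\cA_r$ is an $\alpha_0$-algorithm for
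\[
r=O(\gamma^{-1}\log\log m)=O\bigl((\log m)^{1/4}\log\log m\bigr).
\]
We output $\cA_r(G)$.

Consider a call of $\cA_{j+1}$. It calls $\cA_j$ once on its own input and once for each piece. By Lemma~\ref{lem:family}(i), each arc of its input is passed to at most $1+10\lceil\log m\rceil^2$ of these calls. So on each of the $r+1$ levels of the recursion, the inputs contain at most
\[
m\cdot\bigl(1+10\lceil\log m\rceil^2\bigr)^r=m\cdot2^{O((\log m)^{1/4}(\log\log m)^2)}=m^{1+o(1)}
\]
arcs in total. This also bounds the number of calls with nonempty input on that level. Every input has at most $m$ arcs. By Lemma~\ref{lem:family}, the work done in a call, apart from its recursive calls, is bounded by a fixed polynomial in $m$. Hence the total running time is polynomial.
\end{proof}

\section{Conclusions}

We gave a randomized polynomial time $O(\log n)$-approximation algorithm for \dfvs and \fas in arbitrary weighted digraphs. The constants were chosen to keep the proofs short, and they are large. Several questions remain.
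\begin{enumerate}
\item Is there a deterministic algorithm with the same ratio? Randomness is used only in $\Compress$. However, the guarantee of Lemma~\ref{lem:compress}(ii) refers to the unknown optimum, so the method of conditional expectations does not apply directly.
\item Does the method extend to \textsc{Subset Directed Feedback Vertex Set} and to symmetric multicuts? There an optimal solution may leave large strongly connected components, so Lemma~\ref{lem:basic}(iii) needs a substitute.
\item Can the ratio be reduced to $o(\log n)$? Our argument needs the logarithm in two places. It pays for the first compression, of the partition into singletons, and it makes partitions of large entropy profitable.
\end{enumerate}

\end{document}
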